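\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Stretch factors of Birkhoff sections]{Every transitive Anosov flow realizes\\ every bi-Perron unit}
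\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stretch factors of the Birkhoff sections of a transitive Anosov or pseudo-Anosov flow on a closed oriented 3-manifold. The answer does not depend on the flow: they are exactly the bi-Perron algebraic units. In particular, every bi-Perron unit is the stretch factor of a pseudo-Anosov map of a closed surface. This proves Fried's conjecture on stretch factors, with no need to pass to a power. The proof uses horizontal Goodman surgery to create a large grid of periodic points, and then tilts the section by an integral cohomology class attached to the grid.
\end{abstract}

\maketitle

\section{Introduction}

A \textbf{Birkhoff section} to a flow on a closed 3-manifold is a compact connected surface that meets every forward and backward trajectory, has embedded interior transverse to the flow, and has boundary along closed orbits. Fried \cite{Fri83} proved that transitive Anosov flows have Birkhoff sections, and that their first return maps are pseudo-Anosov. Brunella \cite{Bru95} extended this to transitive pseudo-Anosov flows. The \textbf{stretch factor} of a Birkhoff section is that of its return map.

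One flow has many Birkhoff sections, and it is a basic problem to decide which return maps occur. The Christy--Fried--Ghys conjecture is an instance of this problem. It predicts that a transitive Anosov flow with orientable foliations always has a section whose return map is a linear map of the torus. It is known for flows on graph manifolds \cite{Tsa26}. Barthelm\'e, Salmoiraghi and Tsang \cite{BST26} proved it up to an extra operation, bicontact padding surgery, which changes the flow in order to make room for Dehn twists in a monodromy.

In this paper we keep the flow fixed and ask which stretch factors occur. There is a classical restriction.

\begin{defn}\label{defn:biperron}
A \textbf{bi-Perron unit} is a real algebraic unit $\lambda>1$ such that every Galois conjugate $z\notin\{\lambda,\lambda^{-1}\}$ of $\lambda$ satisfies $\lambda^{-1}<|z|<\lambda$.
\end{defn}

Stretch factors of orientation-preserving pseudo-Anosov maps are bi-Perron units \cite{Fri85,McM03}. The converse problem goes back to \cite{Fri85} and is usually stated as follows.

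\begin{conj}[Fried]\label{conj:fried}
Every bi-Perron unit has a power that is the stretch factor of a pseudo-Anosov map.
\end{conj}

The closest earlier results that we know of are these.
\begin{itemize}
\item Lind \cite{Lin84} characterized the entropies of shifts of finite type. Thurston \cite{Thu14} did so for postcritically finite interval maps and for train track automorphisms of free groups.
\item Pankau \cite{Pan20} proved Conjecture~\ref{conj:fried} for Salem numbers. Liechti--Pankau \cite{LP22} proved it whenever $\lambda+\lambda^{-1}$ is totally real.
\item Baik--Rafiqi--Wu \cite{BRW16} realized the leading eigenvalues of certain $0$--$1$ matrices, and Kenyon has approached cubic units through automorphisms of the 3-torus.
\item Strenner \cite{Str17} determined the algebraic degrees of the stretch factors on a given closed orientable surface.
\end{itemize}

Our main result is that the classical restriction is the only one, for each flow separately.

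\begin{thm}\label{thm:main}
Let $\phi$ be a transitive Anosov or pseudo-Anosov flow on a closed oriented 3-manifold. A real number is the stretch factor of a Birkhoff section to $\phi$ if and only if it is a bi-Perron unit.
\end{thm}

Applying this to a single flow gives Conjecture~\ref{conj:fried} in a sharp form.

\begin{cor}\label{cor:fried}
A real number is the stretch factor of an orientation-preserving pseudo-Anosov map of a closed oriented surface if and only if it is a bi-Perron unit. The map can be chosen to have orientable foliations.
\end{cor}

\begin{cor}\label{cor:fields}
Every Salem number, and every Pisot unit of degree at least $3$, is a stretch factor. Every number field contained in $\R$ is the trace field $\Q(\lambda+\lambda^{-1})$ of a pseudo-Anosov map.
\end{cor}

Two flows are \textbf{almost equivalent} if they become orbit equivalent after finitely many closed orbits are removed from each. The Christy--Fried--Ghys conjecture can be phrased as saying that all transitive Anosov flows with orientable foliations are almost equivalent. It would imply that they all have the same set of stretch factors. Theorem~\ref{thm:main} proves this consequence and identifies the set. It does not prove the conjecture itself, since we do not control the genus of our sections.

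We now describe the construction behind Theorem~\ref{thm:main}.

\subsection{Two operations that do not suffice}

There are two known ways to vary a return map within an almost equivalence class.
\begin{enumerate}
\item One can compose it with Dehn twists along a straight curve, by a theorem of Tsang \cite{Tsa24}. This gives polynomials with large coefficients. But the surface is unchanged, so the degree of the stretch factor is bounded.
\item One can remove some closed orbits and move the section in its fibered cone, as in \cite{Fri85,McM00,Hir10}. This gives polynomials of large degree. But for a fixed set of orbits they have boundedly many terms and bounded coefficients.
\end{enumerate}
The standard constructions of pseudo-Anosov maps have arithmetic limitations too. Thurston's construction only gives totally real trace fields \cite{HL06}, and Penner's never gives a conjugate on the unit circle \cite{SS15}.

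\subsection{Grid shears}

We use the first operation to prepare for the second. Let $f$ be a pseudo-Anosov map and let $c$ be a straight curve that meets $f(c)$. If one twists many times in a thin cylinder around $c$, a square grid of periodic points appears near a point of $c\cap f^{-1}(c)$. We call the resulting map a \textbf{grid shear} of $f$.

Now puncture the grid. An integer matrix $U$ with suitable symmetries, having one entry for each cell, determines a cohomology class $u$ on the mapping torus. Let $\eta$ be the class of the fiber. The stretch factor of $n\eta+u$ is governed by an explicit matrix, to which each cell contributes a term involving $\lambda^{\pm U_{ab}}$. The original map enters only through one rational function, evaluated at $\lambda^n+\lambda^{-n}$.

\subsection{Outline of proof}

Section~\ref{sec:prelim} explains how twisted homology detects stretch factors. Section~\ref{sec:grid} constructs grid shears, and Section~\ref{sec:modify} computes the matrix just mentioned. This reduces the theorem to equations over $\Z[\lambda+\lambda^{-1}]$, which we solve in Section~\ref{sec:weights} using a grid with on the order of $\lambda^n$ rows. The bi-Perron hypothesis is what makes the solution small enough to fit in the grid. Section~\ref{sec:proof} assembles the proof.

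\subsection*{Conventions}

Surfaces and 3-manifolds are connected and oriented, and surface homeomorphisms preserve orientation. Anosov flows count as pseudo-Anosov flows, and linear Anosov maps of the torus count as pseudo-Anosov maps. Singular points have at least three prongs, while punctures may have any positive number. Local systems are real of rank one. We write $\one$ for a vector whose entries all equal $1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pseudo-Anosov maps}

Let $f$ be a pseudo-Anosov map with stretch factor $\Lambda$, and let $S^\circ$ be the complement of its singularities and punctures. Then $S^\circ$ has \textbf{flat coordinates} $(p,q)$, defined up to translation and an overall sign, in which $f$ has derivative $\pm\diag(\Lambda,\Lambda^{-1})$. See \cite{FLP79}.

We write $\oo$ for the orientation local system of the unstable foliation on $S^\circ$. The map $f$ acts on $\oo$, so $\oo$ extends over the mapping torus.

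\begin{prop}\label{prop:necessary}
The number $\Lambda$ is a bi-Perron unit. It is an eigenvalue of $f_*$ on $H_*(S^\circ;\oo)$, and no eigenvalue has larger modulus.
\end{prop}
\begin{proof}
Pass to the double cover determined by $\oo$ if $\oo$ is nontrivial, and fill in the punctures. A lift of $f$ acts on first homology by an integral symplectic matrix. By \cite[Theorem 5.3]{McM03}, the class of the unstable foliation is an eigenvector for a simple eigenvalue $\pm\Lambda$, and all other eigenvalues have smaller modulus. The spectrum is invariant under inversion, so $\Lambda$ is a bi-Perron unit. With coefficients in $\oo$, the class of the unstable foliation is multiplied by $+\Lambda$. The punctures and $H_0$ contribute only roots of unity.
\end{proof}

We will recognize pseudo-Anosov maps by the following theorem.

\begin{thm}[Hiraide \cite{Hir90}, Lewowicz \cite{Lew89}]\label{thm:expansive}
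Every expansive homeomorphism of a closed surface is topologically conjugate to a pseudo-Anosov map.
\end{thm}

\subsection{Fibered cones}

Let $Y$ be the mapping torus of a pseudo-Anosov map of a punctured surface, all of whose singularities are punctures. Let $\eta\in H^1(Y;\Z)$ be the class of the fiber. We compactify $Y$ by blowing up the punctures, and take cross sections to the suspension flow in this compactification. The \textbf{fibered cone} $\cC$ is the interior of the set of classes in $H^1(Y;\R)$ that are nonnegative on every closed orbit in $Y$.

\begin{thm}[Thurston \cite{Thu86}, Fried \cite{Fri82a,Fri82b}]\label{thm:cone}
\leavevmode
\begin{enumerate}
\item $\cC$ is the open cone over a face of the Thurston norm ball, and $\eta\in\cC$.
\item A primitive integral class $\omega$ lies in $\cC$ if and only if it is dual to a connected cross section. The return map is then pseudo-Anosov, with foliations induced by those of the flow. Denote its stretch factor by $\Lambda(\omega)$.
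\item The function $1/\log\Lambda(\omega)$ extends to a continuous function $\Phi$ on $H^1(Y;\R)$ that is positively homogeneous of degree one, positive on $\cC$, and zero elsewhere.
\end{enumerate}
\end{thm}

See also \cite[Expos\'e 14]{FLP79} and \cite[Section 5]{McM00}. For a real class $\omega$, let $L_\omega$ be the local system on $Y$ whose holonomy is $e^{-\omega}$ times that of $\oo$. The next lemma is a homological form of McMullen's description \cite{McM00} of the level set $\{\Phi=1\}$.

\begin{lemma}\label{lemma:detect}
Let $\omega$ be a primitive integral class and let $\lambda>1$. Suppose that $H_*(Y;L_{(\log\lambda)\omega+s\eta})$ is zero for all $s>0$ and nonzero for $s=0$. Then $\omega\in\cC$ and $\Lambda(\omega)=\lambda$.
\end{lemma}
\begin{proof}
Let $\omega'\in\cC$ be primitive and integral. By the Wang sequence, $H_*(Y;L_{(\log t)\omega'})$ is nonzero exactly when $t$ is an eigenvalue of the return map on homology with coefficients in $\oo$. By Proposition~\ref{prop:necessary}, this holds for $t=\Lambda(\omega')$ and fails for $t>\Lambda(\omega')$.

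Nonvanishing of homology is a closed condition on the local system, and rational rays are dense. Hence the homology is nonzero at every point of $\{\Phi=1\}$. The function $s\mapsto\Phi((\log\lambda)\omega+s\eta)$ tends to infinity and never equals $1$ for $s>0$. So $\Phi((\log\lambda)\omega)\geq1$, which means that $\omega\in\cC$ and $\Lambda(\omega)\leq\lambda$. Nonvanishing at $s=0$ gives $\lambda\leq\Lambda(\omega)$.
\end{proof}

\subsection{Almost equivalence}

The following two lemmas let us move between flows and maps.

\begin{lemma}\label{lemma:closedsurface}
Every transitive pseudo-Anosov flow is almost equivalent to the suspension of a pseudo-Anosov map of a closed surface.
\end{lemma}
\begin{proof}
Take a Birkhoff section and puncture the singularities of its return map. Let $Y$ be the mapping torus. We can fill in the punctures unless some have only one prong. This never happens if the foliations are orientable. In general we change the section.

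Let $\overline Y$ be the closed mapping torus, and let $\gamma_1,\dots,\gamma_j$ be its one-pronged orbits. The closure of $\cC$ contains no line, so the closed orbits in $Y$ span $H_1(\overline Y;\Q)$. Hence a positive multiple of $\sum\gamma_i$ is homologous to an integral combination of such orbits. Remove those as well. Linking with the resulting null-homologous cycle gives an integral class $u$ that is nonzero on the meridian of each $\gamma_i$.

For large $n$, the class $n\eta+u$ is in the fibered cone. Where $u$ vanishes on the meridian, the boundary slope and the number of prongs are unchanged. On any other boundary torus, the slopes are distinct for distinct $n$ and converge to the meridian. The number of prongs is the intersection number of the slope with the degeneracy curve, so it tends to infinity. Thus there are no one-pronged punctures for large $n$.
\end{proof}

\begin{lemma}\label{lemma:transfer}
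Suppose a transitive pseudo-Anosov flow $\phi$ is almost equivalent to the suspension of a pseudo-Anosov map $g$. Let $Y$ be the mapping torus of $g$, punctured at a nonempty finite invariant set containing the singularities. For each primitive integral class $\omega$ in the fibered cone of $Y$, the flow $\phi$ has a Birkhoff section with stretch factor $\Lambda(\omega)$.
\end{lemma}
\begin{proof}
Removing more closed orbits from $Y$ only adds punctures to the cross section dual to $\omega$. So we may assume that an orbit equivalence identifies $Y$ with the complement of a finite set of closed orbits of $\phi$, and that this set contains the singular orbits and the boundary of some Birkhoff section.

The fibered cone is determined by the closed orbits, so it is the same for the two flows. Hence $\omega$ is dual to a connected cross section of the blow-up of $\phi$. Its stretch factor is $\Lambda(\omega)$, because the monodromy depends only on $(Y,\omega)$. Blow down as in \cite{Fri83} or \cite[Section 3.1]{BST26}. Meridional boundary components collapse to interior points, the others cover closed orbits, and we obtain the required Birkhoff section.
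\end{proof}

A \textbf{straight curve} is a closed curve that avoids the singularities and is a straight line in flat coordinates. It is embedded, it is the core of a flat cylinder, and its slope is neither $0$ nor $\infty$.

\begin{thm}[{Tsang \cite[Theorem 1.3 and Corollary 1.5]{Tsa24}}]\label{thm:tsang}
Let $f$ be a pseudo-Anosov map of a closed surface, and let $c$ be a straight curve. If $k$ is an integer with the same sign as the slope of $c$, then the mapping class $\tau_c^kf$ is pseudo-Anosov, and its suspension flow is almost equivalent to that of $f$.
\end{thm}

The sign of the Dehn twist is the one that reinforces the hyperbolicity of $f$: a segment crossing $c$ in the direction of increasing $p$ is dragged along $c$ in the direction of increasing $p$. An earlier result of this kind on the torus is in \cite{DS19}.

\section{Grid shears}\label{sec:grid}

From now on, $f$ is a pseudo-Anosov map of a closed surface $S$, with stretch factor $\Lambda$ and singular set $\Sigma$.

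\subsection{The construction}

\begin{lemma}\label{lemma:curve}
There is a straight curve $c$ that intersects $f(c)$.
\end{lemma}
\begin{proof}
Choose a slope $\theta\neq0,\infty$ that is not the slope of a saddle connection or of a straight curve. Every infinite ray of slope $\theta$ is then dense. The slopes of straight curves are dense \cite{Mas86}, so there are straight curves $c_j$ whose slopes tend to $\theta$. We may assume that they have a Hausdorff limit.

No $c_j$ stays in a small neighborhood of $\Sigma$, so the limit contains a regular point. It then contains the trajectory of slope $\theta$ through that point, and so equals $S$. Fix a regular point $z$. For large $j$, both $c_j$ and $f(c_j)$ contain segments of a definite length centered very close to $f(z)$. Their slopes are close to $\theta$ and $\Lambda^{-2}\theta$, so they cross.
\end{proof}

Fix such a curve $c$ and a point $z\in c$ with $f(z)\in c$. Rescaling $p$ and $q$, and replacing $q$ by $-q$ if needed, we may assume that one circuit of $c$ has displacement $(1,1)$. Define coordinates $(x,y)\in\R/\Z\times[-3\delta,3\delta]$ on a thin cylinder around $c$, centered at $z$, by
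\[
(p,q)=x\,(1,1)+y\,(\Lambda^{-1},\Lambda).
\]
Put $\kappa=\Lambda+\Lambda^{-1}$, and write $f(z)=(x_0,0)$ with $0\leq x_0<1$. Choose $\delta<1/(10\kappa)$ so small that on the square $B=[-\delta,\delta]^2$ we have
\begin{equation}\label{eq:localf}
f(x,y)=(x_0,0)\pm(\kappa x+y,\,-x).
\end{equation}

Suppose $\psi$ is a continuous piecewise linear function that equals an integer constant on each component of $\{|y|\geq2\delta\}$. The \textbf{shear} $\sigma_\psi$ is the homeomorphism of $S$ given by $(x,y)\mapsto(x-\psi(y),y)$ on the cylinder and by the identity elsewhere. We trivialize $\oo$ on the cylinder by the direction of increasing $p$, and let shears act on $\oo$ preserving this trivialization.

\begin{constr}[Base map]\label{constr:base}
Let $\psi(y)=x_0-\kappa y$ for $|y|\leq\delta$. Let $\psi=0$ for $y\leq-2\delta$ and $\psi=1$ for $y\geq2\delta$, and interpolate linearly. Note that $\psi$ is nondecreasing outside $[-\delta,\delta]$. Set $f_0=\sigma_\psi f$. By \eqref{eq:localf}, $f_0$ preserves $B$ and acts on it by the quarter turn
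\[
\rho(x,y)=\pm(y,-x).
\]
\end{constr}

\begin{constr}[Grid shear]\label{constr:grid}
Let $P$ be a positive integer. Let $\chi$ be the continuous function that equals $2Py/\delta$ on $[0,\delta]$, equals $Py/\delta$ on $[-\delta,0]$, and is locally constant elsewhere. The \textbf{grid shear} of size $P$ is
\[
g=\sigma_\chi f_0=\sigma_{\chi+\psi}f.
\]
The function $\chi+\psi$ is nondecreasing, with total increase $3P+1$. So $g$ represents a mapping class to which Theorem~\ref{thm:tsang} applies.

The \textbf{grid} is the finite set $Z=B\cap(\delta/P)\Z^2$. The shear $\sigma_\chi$ fixes the circles $y\in(\delta/P)\Z$ pointwise, and $\rho(Z)=Z$. Hence $g(Z)=Z$.

Let $I=\{\pm1,\dots,\pm P\}$. For $a>0$, the \textbf{lane} $A_a$ is the annulus $(a-1)\delta/P<y<a\delta/P$, and $A_{-a}$ is its image under $y\mapsto-y$. The shear $\sigma_\chi$ twists $k_a$ times in $A_a$, where
\[
k_a=2\quad\text{for }a>0,\qquad k_a=1\quad\text{for }a<0.
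\]
The \textbf{rows} are the sets $R_a=A_a\cap\operatorname{int}B$, the \textbf{columns} are the sets $\rho(R_b)$, and the \textbf{cell} $(a,b)$ is $R_a\cap\rho(R_b)$. Since $\rho^2(R_b)=R_{-b}$, the map $\rho$ sends the cell $(a,b)$ to the cell $(-b,a)$.
\end{constr}

\subsection{Hyperbolicity}

We need $Z$ to consist of periodic points of a pseudo-Anosov map. So we must study the homeomorphism $g$ itself, and not only its mapping class. We use a cone argument of the kind familiar from Goodman's surgery \cite{Goo83}.

\begin{prop}\label{prop:hyperbolic}
The grid shear $g$ is topologically conjugate to a pseudo-Anosov map. Its singularities lie in $\Sigma$. The orientation system of its unstable foliation is $\oo$, with the action of $g$ specified above.
\end{prop}
\begin{proof}
Call a piecewise linear path in $S\setminus\Sigma$ \emph{horizontal} if $p$ is locally strictly monotone along it and $|dq|\leq|dp|$. Its \emph{width} is $\int|dp|$. Define \emph{vertical} paths and their \emph{height} by exchanging $p$ and $q$.

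As $\chi+\psi$ is nondecreasing, each linear piece of $\sigma_{\chi+\psi}$ has derivative
\[
(\dot p,\dot q)\longmapsto(\dot p,\dot q)+k(\dot p-\dot q)(1,1)
\]
for some $k\geq0$. This map preserves the cone $\dot p\geq|\dot q|$ and does not decrease $\dot p$ there. Its inverse preserves the cone $\dot q\geq|\dot p|$ and does not decrease $\dot q$ there. Hence $g$ takes horizontal paths to horizontal paths, and multiplies their widths by at least $\Lambda$ and at most some constant $C$. The same holds for $g^{-1}$ and vertical paths.

A horizontal path is transverse to the stable foliation of $f$, so it minimizes $\int|dp|$ in its homotopy class \cite[Expos\'e 5]{FLP79}. Thus there is $\varepsilon_0>0$ such that the endpoints of a horizontal path of width $w\leq\varepsilon_0$ are at distance at least $w$. It follows that the endpoints of any short horizontal segment are at distance at least $\varepsilon_0/C$ at some forward time. The same holds for vertical segments at some backward time.

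Choose a neighborhood $V$ of $\Sigma$ on which $g=f$, and which contains no full orbit outside $\Sigma$. Suppose two distinct orbits stay very close for all time. They are not both singular, so at some time one of them is outside $V$. At that time they are joined by a short straight segment in $S\setminus\Sigma$. This segment is horizontal or vertical, contradicting the previous paragraph. So $g$ is expansive, and Theorem~\ref{thm:expansive} applies.

Now work near a point of $S\setminus\Sigma$. Two distinct points of a small local unstable set of $g$ stay close in backward time, so the segment joining them is horizontal. Thus $p$ is injective on these sets. Therefore the unstable foliation is nonsingular there, and $p$ orients it locally. The action of $g$ on these orientations is its action on the directions of horizontal paths, which is the specified action on $\oo$.
\end{proof}

\section{Modifying the stretch factor}\label{sec:modify}

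Fix a real number $\lambda>1$. Let $g$ be a grid shear, let $S^\circ=S\setminus(\Sigma\cup Z)$, and let $Y$ be the mapping torus of $g$ on $S^\circ$.

\subsection{Weights}

A \textbf{weight matrix} is an integer matrix $U=(U_{ab})_{a,b\in I}$ satisfying
\begin{equation}\label{eq:weight}
U_{-b,a}=-U_{ab}.
\end{equation}

\begin{constr}[The class of a weight matrix]\label{constr:class}
We define a local system $L^U$ on $S^\circ$. It is trivial, with basis $1$, on each cell and on the complement of $B$. We glue these pieces across the edges of the grid by two rules.
\begin{itemize}
\item Along a row, the section equal to $1$ on every cell is flat.
\item Along a column, the section equal to $\lambda^{U_{ab}}$ on the cell $(a,b)$ is flat.
\end{itemize}
In both cases the section continues as $1$ outside $B$, at both ends.

Lift $f_0$ to $L^U$ by multiplication by $1$ outside $B$, and by $\lambda^{-U_{ab}}$ on the cell $(a,b)$. By \eqref{eq:weight}, this exchanges the row sections with the column sections, so it respects the gluing. Its fourth power is the identity over $B$. Lift $\sigma_\chi$ by preserving the section $1$ on each lane. Together these give a lift of $g$, so $L^U$ extends over $Y$.

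All the factors used are integer powers of $\lambda$. Hence the holonomy of the extension is $\lambda^{-u}$ for a class $u\in H^1(Y;\Z)$. Consider a loop in $S^\circ$ that enters $B$ along a column, turns in the cell $(a,b)$, and leaves along a row. The class $u$ takes the value $\pm U_{ab}$ on it, and $\eta$ takes the value $0$. In particular, if some entry of $U$ is $1$, then $n\eta+u$ is primitive for every integer $n$.
\end{constr}

Put $L=\oo\otimes L^U$. For $T>0$, the Wang sequence gives
\begin{equation}\label{eq:wang}
H_*(Y;L_{(\log T)\eta+(\log\lambda)u})\neq0
\iff T\text{ is an eigenvalue of }g_*\text{ on }H_*(S^\circ;L).
\end{equation}
The group $H_0(S^\circ;L)$ either vanishes or has eigenvalue $\pm1$, so for $T>1$ only $H_1$ matters.

\subsection{The contribution of the base map}

Orient $c$ in the direction of increasing $x$, and regard it as a cycle with coefficients in $\oo$. We normalize the intersection pairing $\langle\cdot,\cdot\rangle$ so that a path $\gamma$ crossing $c$ in the direction of decreasing $y$ contributes $+1$ to $\langle\gamma,c\rangle$. Define
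\[
G(T)=\sum_{j\geq1}\langle f_{0*}^jc,c\rangle\,T^{-j},
\]
with pairings taken in $H_1(S\setminus\Sigma;\oo)$. This series does not depend on $P$, $U$ or $\lambda$.

\begin{lemma}\label{lemma:G}
$G$ is a rational function of $T+T^{-1}$ with rational coefficients. Moreover $G(T)=i_0T^{-1}+O(T^{-2})$, where $i_0=|c\cap f(c)|\geq1$.
\end{lemma}
\begin{proof}
The pairing on $H_1(S\setminus\Sigma;\oo)$ is skew-symmetric, defined over $\Q$, and preserved by $F=f_{0*}$. So $A=F+F^{-1}$ is self-adjoint. Put $m=T+T^{-1}$. From $(T-F)(T-F^{-1})=T(m-A)$ we get
\[
G(T)=\langle F(T-F)^{-1}c,c\rangle=\langle F(m-A)^{-1}c,c\rangle-T^{-1}\langle(m-A)^{-1}c,c\rangle.
\]
The last term vanishes, because $(m-A)^{-1}$ is self-adjoint and the pairing is skew-symmetric. This proves the first claim.

Shears do not change the pairing with $c$, so the leading coefficient is $\langle f_*c,c\rangle$. The coefficients in $\oo$ orient $f(c)$ in the direction $(\Lambda,\Lambda^{-1})$, along which $y$ decreases. So every crossing counts $+1$.
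\end{proof}

\subsection{A determinant formula}

Let $D=\diag(k_a)_{a\in I}$, and define an $I\times I$ matrix $H(T)$ by
\begin{equation}\label{eq:H}
H_{ab}(T)=G(T)+\frac{\lambda^{U_{ab}}+\lambda^{-U_{ab}}-2}{2(T+T^{-1})}+\frac{\lambda^{U_{ab}}-\lambda^{-U_{ab}}}{2(T-T^{-1})}.
\end{equation}

\begin{prop}\label{prop:determinant}
There is a constant $T_0>1$, depending only on $f_0$, with the following property. Let $U$ be a weight matrix with $U_{a,-b}=-U_{ab}$ for all $a,b$. A number $T\geq T_0$ is an eigenvalue of $g_*$ on $H_1(S^\circ;L)$ if and only if $\det(\mathrm{Id}-H(T)D)=0$.
\end{prop}
\begin{proof}
After an isotopy relative to $B$, we may assume that $f_0$ equals $\rho$ on a slightly larger square $B'$ contained in $\{|y|<2\delta\}$. This does not affect homology.

Apply the Mayer--Vietoris sequence to the decomposition of $S^\circ$ along $\partial B'$. The map $f_0$ has finite order on the homology of $B'\setminus Z$ and of $\partial B'$. Its action on the homology of the exterior does not depend on $P$, $U$ or $\lambda$. So we can choose $T_0$ larger than the spectral radius of $f_{0*}$ on $H_1(S^\circ;L)$, uniformly in these data. We also take it large enough that $G$ converges.

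\textbf{Reducing to the lanes.}
The core of $A_a$, with the section $1$, is a cycle $c_a$ with coefficients in $L$. With the dual section it is a cycle $c_a^*$ with coefficients in the dual system. The usual formula for Dehn twists reads
\[
\sigma_{\chi*}v=v+\sum_ak_a\langle v,c_a^*\rangle c_a.
\]
For $T\geq T_0$ it follows that
\[
\det(T-g_*)=\det(T-f_{0*})\det(\mathrm{Id}-H'D),\qquad
H'_{ab}=\sum_{j\geq1}\langle f_{0*}^jc_b,c_a^*\rangle T^{-j}.
\]
It remains to show that $H'=H(T)$.

\textbf{Separating the square from its exterior.}
Let $c'$ be the circle $y=2\delta$. In homology, $c_a=c'+d_a$. Here $d_a$ is a loop in the interior of $B'$ that runs along $R_a$ and returns above $B$. The dual cycles decompose in the same way.

The iterates of $c'$ stay outside $B'$, where $L=\oo$, and the iterates of $d_b$ stay inside. So the mixed pairings vanish, and
\[
H'_{ab}=G(T)+\sum_{j\geq1}\langle f_{0*}^jd_b,d_a^*\rangle T^{-j}.
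\]

\textbf{Computing inside the square.}
We need three facts.
\begin{enumerate}
\item $\langle d_b,d_a^*\rangle=0$. Indeed, the circles $c_a$, $c_b$ and $c'$ can be made disjoint.
\item $f_{0*}^2d_b=-d_{-b}$, modulo the class of $\partial B'$, which pairs trivially with every $d_a^*$. Indeed, $\rho^2=-\mathrm{id}$ carries $R_b$ to $R_{-b}$ and reverses its direction, while preserving the row section and the trivialization of $\oo$.
\item $\langle f_{0*}d_b,d_a^*\rangle=\lambda^{U_{ab}}-1$.
\end{enumerate}
To see (3), note that the sign in $\rho$ is also the sign by which $f_0$ acts on $\oo$ over $B$. Thus for either sign, the cycle $f_{0*}d_b$ runs along $\rho(R_b)$ in the direction of decreasing $y$, carrying the column section. It meets $d_a$ once inside $B$, and this crossing contributes $\lambda^{U_{ab}}$. Two loops in the disc $B'$ have ordinary intersection number zero, and all coefficients outside $B$ equal $1$. So the crossings outside $B$ contribute $-1$ in total.

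Hence the terms with $j$ even vanish. The coefficient of $T^{-j}$ is $\lambda^{U_{ab}}-1$ for $j\equiv1\pmod4$, and $1-\lambda^{U_{a,-b}}$ for $j\equiv3\pmod4$. Summing,
\[
H'_{ab}=G(T)+\frac{T(\lambda^{U_{ab}}-1)-T^{-1}(\lambda^{-U_{ab}}-1)}{T^2-T^{-2}}=H_{ab}(T).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:criterion}
For every $d$ there is $n_0=n_0(f_0,\lambda,d)$ such that the following holds for all $n\geq n_0$ and all $P$. Let $U$ be as in Proposition~\ref{prop:determinant}, with all entries in $[-d,d]$ and some entry equal to $1$. If $H(\lambda^n)D$ fixes a vector with positive entries, then $n\eta+u$ is a primitive class in the fibered cone of $Y$, with stretch factor $\lambda$.
\end{cor}
\begin{proof}
Each entry of $H$ is one of $2d+1$ fixed rational functions, and
\[
H_{ab}(T)=(i_0-1+\lambda^{U_{ab}})T^{-1}+O(T^{-2}).
\]
The leading coefficients are positive. Choose $n_0$ so that $\lambda^{n_0}\geq T_0$ and all these functions are positive and strictly decreasing on $[\lambda^{n_0},\infty)$.

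By the Perron--Frobenius theorem, $H(T)D$ has spectral radius $1$ at $T=\lambda^n$, and spectral radius less than $1$ for $T>\lambda^n$. By Proposition~\ref{prop:determinant} and \eqref{eq:wang}, the primitive class $n\eta+u$ satisfies the hypothesis of Lemma~\ref{lemma:detect}.
\end{proof}

\section{Choosing the weights}\label{sec:weights}

In this section $\lambda$ is a bi-Perron unit. Set
\[
\mu=\lambda+\lambda^{-1},\qquad K=\Q(\mu),\qquad \cO=\Z[\mu],\qquad d=[K:\Q].
\]
Our goal is the following statement.

\begin{prop}\label{prop:weights}
For arbitrarily large $n$, there exist a size $P$ and a weight matrix $U$ with the following properties. We have $U_{a,-b}=-U_{ab}$, all entries lie in $[-d,d]$, some entry equals $1$, and $H(\lambda^n)D$ fixes a vector with positive entries.
\end{prop}

Write
\[
[j]=\frac{\lambda^j-\lambda^{-j}}{\lambda-\lambda^{-1}}.
\]
Then $[0]=0$, $[1]=1$ and $[j+1]=\mu[j]-[j-1]$. So $[1],\dots,[d]$ is a $\Z$-basis of $\cO$. The recurrence can be run backwards, so it is purely periodic modulo $3\cO$. Hence the set $\mathcal N=\{n>0:[n]\in3\cO\}$ is infinite. All asymptotic notation below refers to $n\to\infty$ in $\mathcal N$, and we put $T=\lambda^n$.

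For a scalar, vector or matrix $x$ over $K\subset\R$, let $|x|$ be the largest absolute value of an entry. Let $\|x\|=\max_\iota|\iota x|$, where $\iota$ ranges over the embeddings of $K$ in $\mathbb C$. If $\iota\neq\mathrm{id}$, then $\iota\mu=z+z^{-1}$ for a conjugate $z\neq\lambda^{\pm1}$ of $\lambda$. So the bi-Perron condition gives $\varepsilon>0$ with
\begin{equation}\label{eq:dominant}
[n]\asymp T,\qquad |\iota[n]|=O(T^{1-\varepsilon})\quad\text{for }\iota\neq\mathrm{id}.
\end{equation}
As in the work of Lind \cite{Lin84} and Thurston \cite{Thu14}, we will exploit the dominance of one embedding to find lattice points in a prescribed region.

\subsection{Small symmetric matrices}

\begin{lemma}\label{lemma:round}
Let $x,b\in\cO^r$. Suppose that the entries of $x$ generate the unit ideal. Suppose also that there are $K$-linearly independent vectors $v_1,\dots,v_{r-1}\in\cO^r$ with $v_i\cdot x=0$ and $\|v_i\|\leq R$. Then there is a symmetric matrix $E$ over $\cO$ with $Ex=b$ and
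\[
\|E\|\leq C\Big(R^2+\max_\iota\frac{|\iota b|}{|\iota x|}\Big),
\]
where $C$ depends only on $r$ and $\cO$.
\end{lemma}
\begin{proof}
Whenever $l\cdot x=1$, the symmetric matrix $E(l)=bl^{\mathsf t}+lb^{\mathsf t}-(b\cdot x)ll^{\mathsf t}$ sends $x$ to $b$. Choose one such vector $l_0$ over $\cO$. Choose another, $l_1$, over $K\otimes\R$, which is a product of copies of $\R$ and $\mathbb C$. In each factor, let $l_1$ be supported at an entry of $\iota x$ of largest modulus. Then $\|E(l_1)\|\leq(r+2)\max_\iota|\iota b|/|\iota x|$.

The difference $E(l_1)-E(l_0)$ is symmetric and annihilates $x$. Since the $v_i$ span $x^\perp$, it has the form $\sum_{i\leq j}t_{ij}(v_iv_j^{\mathsf t}+v_jv_i^{\mathsf t})$ with $t_{ij}\in K\otimes\R$. Replace each $t_{ij}$ by a nearest point of the lattice $\cO$, and add the resulting sum to $E(l_0)$. This gives an integral solution that differs from $E(l_1)$ by $O(R^2)$.
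\end{proof}

The next lemma will absorb the denominator of $G$.

\begin{lemma}\label{lemma:digits}
For every $C\geq1$ there is an integer $r$ with the following property. Suppose that for each large $n\in\mathcal N$ we are given $t=\alpha/\beta$, with $\alpha,\beta\in\cO$ and $\|\alpha\|,\|\beta\|\leq T^C$, and suppose that $|t|\to0$. Then for large $n\in\mathcal N$ there are $w\in K^r$ and a symmetric $r\times r$ matrix $E$ over $\cO$ such that
\[
\sum_iw_i=t,\qquad E(\one+3w)=[n]w,\qquad |w|\to0,\qquad\|E\|=o(T).
\]
\end{lemma}
\begin{proof}
The norm of $\beta$ is a nonzero integer, so $|\beta|\geq T^{-C(d-1)}$. Multiply $\alpha$ and $\beta$ by $3[n]^j$, where $j$ is a large integer depending only on $C$ and $\lambda$. By \eqref{eq:dominant}, and because $|t|\leq1$ eventually, we may then assume
\[
\beta\in3\cO,\qquad\|\alpha\|\leq\|\beta\|=|\beta|,\qquad T\leq|\beta|\leq T^{C'},
\]
where $C'$ is an integer depending only on $C$ and $\lambda$. Set $r=10C'+4$.

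Let $Q=\lceil T^{1/5}\rceil$, and define $J$ by $Q^{J+1}\leq|\beta|<Q^{J+2}$. Then $0\leq J\leq5C'$. Define vectors of length $r$ by
\[
\zeta=(0,\ \alpha,\ 1,-1,\ Q,-Q,\ \dots,\ Q^J,-Q^J,\ 0,\dots,0),\qquad
w=\frac{\zeta}{\beta},\qquad x=\frac\beta3\one+\zeta.
\]
Then $\sum w_i=t$ and $|w|\leq\max(|t|,Q^{-1})\to0$. Since $x=\frac\beta3(\one+3w)$, the equation for $E$ is
\[
Ex=b,\qquad\text{where }b=\tfrac13[n]\zeta\in\cO^r.
\]
We check the hypotheses of Lemma~\ref{lemma:round}. The entries of $x$ generate the unit ideal, since $x_3-x_1=1$.

Let $e_1,\dots,e_r$ be the standard basis. For $0\leq j\leq J$ put $y_j=e_{2j+3}-e_1$, so that $y_j\cdot x=Q^j$. We have $\|x_i\|=O(Q^{J+2})$. Expanding the integer coordinates of $x_i$ in base $Q$, we can write
\[
x_i=\sum_{j=0}^J\gamma_{ij}Q^j,\qquad\gamma_{ij}\in\cO,\quad\|\gamma_{ij}\|=O(Q^2).
\]
The vectors $y_{j+1}-Qy_j$ and $e_i-\sum_j\gamma_{ij}y_j$ are orthogonal to $x$ and have norm $O(Q^2)$. Modulo their span, every $e_i$ is a multiple of $y_0$. So $r-1$ of them are independent, and we may take $R=O(Q^2)$.

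Finally, $\zeta_i=x_i-x_1$, so $|\iota\zeta|\leq2|\iota x|$ for every $\iota$. For $\iota\neq\mathrm{id}$, this and \eqref{eq:dominant} give $|\iota b|/|\iota x|=O(T^{1-\varepsilon})$. For $\iota=\mathrm{id}$ we have $|b|/|x|\leq[n]\,|w|=o(T)$. As $R^2=O(T^{4/5})$, Lemma~\ref{lemma:round} gives $\|E\|=o(T)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:weights}}

\begin{proof}
\textbf{Choosing the size.}
Put
\[
\nu=\sum_{e=1}^d(\lambda^e+\lambda^{-e}-2)>0,\qquad
\Theta=\Big(2d\,G(T)+\frac{\nu}{T+T^{-1}}\Big)^{-1}.
\]
Note that $\nu$ and $m=T+T^{-1}$ lie in $\cO$, and that $\|m\|=O(T)$. By Lemma~\ref{lemma:G}, we have $\Theta\sim T/(2di_0+\nu)$, and $\Theta$ is the value at $m$ of a fixed rational function over $K$. So $\Theta=\alpha_0/\beta_0$, where $\alpha_0,\beta_0\in\cO$ and $\|\alpha_0\|,\|\beta_0\|$ are bounded by a fixed power of $T$.

For any fixed positive integer $r$, set
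\[
h=\Big\lfloor\frac{\Theta}{3r}\Big\rfloor,\qquad
t=\frac\Theta h-3r=\frac{\alpha_0-3rh\beta_0}{h\beta_0}.
\]
Then $h\asymp T$ and $0\leq t<3r/h\to0$. Since $3rh\leq\Theta$, the displayed numerator and denominator have $\|\cdot\|\leq T^C$ for a constant $C$ that does not depend on $r$. We may therefore take $r$ to be the integer that Lemma~\ref{lemma:digits} provides for this $C$. For large $n\in\mathcal N$, let $w$ and $E$ be given by that lemma. Put $\ell=2dh$ and $P=r\ell$.

\textbf{Filling in the grid.}
Write $E_{ij}=\sum_{e=1}^dE_{ij}^{(e)}[e]$ with integer coefficients. These coefficients are $o(T)$, so for large $n$ the integers $h\pm E_{ij}^{(e)}$ are positive. For fixed $i,j$ they add up to $\ell$. Choose functions
\[
W_{ij}=W_{ji}\colon\Z/\ell\to\{\pm1,\dots,\pm d\}
\]
such that $W_{ij}$ takes the value $\pm e$ exactly $h\pm E_{ij}^{(e)}$ times. Then
\begin{equation}\label{eq:sums}
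\begin{aligned}
\sum_{s}\big(\lambda^{W_{ij}(s)}+\lambda^{-W_{ij}(s)}-2\big)&=2h\nu,\\
\sum_{s}\big(\lambda^{W_{ij}(s)}-\lambda^{-W_{ij}(s)}\big)&=2(\lambda-\lambda^{-1})E_{ij}.
\end{aligned}
\end{equation}

Identify $\{1,\dots,P\}$ with $\{1,\dots,r\}\times\Z/\ell$. For $a,b\in I$ with $|a|=(i,s)$ and $|b|=(j,s')$, define
\[
U_{ab}=\sgn(a)\sgn(b)\,W_{ij}(s+s'),\qquad\xi_a=1+\sgn(a)w_i.
\]
The matrix $U$ is symmetric and odd in each index. So it satisfies \eqref{eq:weight} and $U_{a,-b}=-U_{ab}$. Its entries lie in $[-d,d]$ and include $1$. The vector $\xi$ is positive for large $n$, because $|w|\to0$.

\textbf{Checking the equation.}
For $b=(j,s')>0$ we have
\[
k_b\xi_b+k_{-b}\xi_{-b}=3+w_j,\qquad k_b\xi_b-k_{-b}\xi_{-b}=1+3w_j.
\]
The first two terms of \eqref{eq:H} are even in $b$, and the third is odd. So \eqref{eq:sums} gives
\begin{align*}
(H(T)D\xi)_a
&=\Big(\ell\,G(T)+\frac{h\nu}{T+T^{-1}}\Big)\sum_j(3+w_j)+\frac{\sgn(a)}{[n]}\sum_jE_{ij}(1+3w_j)\\
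&=\frac h\Theta(3r+t)+\sgn(a)w_i\\
&=\xi_a.\qedhere
\end{align*}
\end{proof}

\section{Proof of main results}\label{sec:proof}

We first record what the construction gives for maps.

\begin{thm}\label{thm:maps}
Let $f$ be a pseudo-Anosov map of a closed surface and let $\lambda$ be a bi-Perron unit. Then $f$ has a grid shear whose mapping torus, punctured at $\Sigma\cup Z$, has a connected cross section with stretch factor $\lambda$.
\end{thm}
\begin{proof}
Fix a base map $f_0$ as in Construction~\ref{constr:base}. Apply Proposition~\ref{prop:weights} with $n\geq n_0(f_0,\lambda,d)$. The grid shear of the resulting size is pseudo-Anosov by Proposition~\ref{prop:hyperbolic}, and Corollary~\ref{cor:criterion} provides the cross section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every stretch factor is a bi-Perron unit by Proposition~\ref{prop:necessary}.

Conversely, let $\lambda$ be a bi-Perron unit. By Lemma~\ref{lemma:closedsurface}, $\phi$ is almost equivalent to the suspension of a pseudo-Anosov map $f$ of a closed surface. Let $g$ be the grid shear given by Theorem~\ref{thm:maps}. Isotopic pseudo-Anosov maps are conjugate \cite[Expos\'e 12]{FLP79}. So by Theorem~\ref{thm:tsang}, the suspension of $g$ is almost equivalent to that of $f$, and hence to $\phi$. Lemma~\ref{lemma:transfer} now gives a Birkhoff section to $\phi$ with stretch factor $\lambda$.
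\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fried}]
Necessity is again Proposition~\ref{prop:necessary}. For sufficiency, apply Theorem~\ref{thm:maps} to the torus map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Here $\oo$ is trivial on the mapping torus of the grid shear, so the return map of the cross section has orientable foliations. Each puncture therefore has an even number of prongs. Filling in the punctures gives a pseudo-Anosov map of a closed surface with stretch factor $\lambda$.
\end{proof}

This last proof does not use Theorem~\ref{thm:tsang}.

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
Salem numbers are bi-Perron units by definition. If $\lambda$ is a Pisot unit of degree at least $3$, its other conjugates have moduli less than $1$, with product $\lambda^{-1}$. There are at least two of them, so each modulus exceeds $\lambda^{-1}$.

Every real number field is generated by a Pisot number $\mu$, and after taking a power we may assume $\mu\geq3$. Define the unit $\lambda>2$ by $\lambda+\lambda^{-1}=\mu$. Each conjugate $z\neq\lambda^{\pm1}$ satisfies $|z+z^{-1}|<1$, and hence $\frac12<|z|<2$. So $\lambda$ is a bi-Perron unit. In all three cases Corollary~\ref{cor:fried} applies.
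\end{proof}

\begin{rmk}
Some authors allow the conjugates in Definition~\ref{defn:biperron} to lie in the closed annulus. Conjecture~\ref{conj:fried} holds in that form too. Suppose a conjugate $z$ has modulus $\lambda'\in\{\lambda,\lambda^{-1}\}$. Let $\iota$ range over the Galois group of the splitting field. The three vectors $(\log|\iota z|)_\iota$, $(\log|\iota\bar z|)_\iota$ and $(\log|\iota\lambda'|)_\iota$ have the same Euclidean length. The third is the midpoint of the first two, so all three are equal. By Kronecker's theorem, $z/\lambda'$ is a root of unity. Hence some power of $\lambda$ satisfies Definition~\ref{defn:biperron}.
\end{rmk}

\section{Discussion and further questions}

\subsection{Genus}

Theorem~\ref{thm:main} shows that stretch factors alone cannot distinguish flows. The construction is wasteful in topology, since the grid has on the order of $\lambda^{2n}$ points. It is natural to record the genus as well.

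\begin{quest}
Given $\phi$ and $\lambda$, what is the least genus of a Birkhoff section to $\phi$ with stretch factor $\lambda$? Is every bi-Perron unit the stretch factor of a pseudo-Anosov braid?
\end{quest}

\subsection{Signs of boundary orbits}

We have not controlled the signs of the boundary components of our sections. Bicontact padding surgery \cite{BST26} uses sections whose boundary components all have the same sign, and for Anosov flows such sections are tied to the skew condition.

\begin{quest}
Let $\phi$ be a skew Anosov flow. Which bi-Perron units are stretch factors of Birkhoff sections to $\phi$ whose boundary components all have the same sign?
\end{quest}

\begin{thebibliography}{McM03}

\bibitem[BRW16]{BRW16} H.~Baik, A.~Rafiqi and C.~Wu, \emph{Constructing pseudo-Anosov maps with given dilatations}, Geom. Dedicata 180 (2016).

\bibitem[BST26]{BST26} T.~Barthelm\'e, F.~Salmoiraghi and C.~C.~Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.

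\bibitem[Bru95]{Bru95} M.~Brunella, \emph{Surfaces of section for expansive flows on three-manifolds}, J. Math. Soc. Japan 47 (1995).

\bibitem[DS19]{DS19} P.~Dehornoy and M.~Shannon, \emph{Almost equivalence of algebraic Anosov flows}, preprint (2019).

\bibitem[FLP79]{FLP79} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[Fri82a]{Fri82a} D.~Fried, \emph{Flow equivalence, hyperbolic systems and a new zeta function for flows}, Comment. Math. Helv. 57 (1982).

\bibitem[Fri82b]{Fri82b} D.~Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem[Fri83]{Fri83} D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).

\bibitem[Fri85]{Fri85} D.~Fried, \emph{Growth rate of surface homeomorphisms and flow equivalence}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[Goo83]{Goo83} S.~Goodman, \emph{Dehn surgery on Anosov flows}, Geometric dynamics, Lecture Notes in Math. 1007, Springer (1983).

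\bibitem[Hir90]{Hir90} K.~Hiraide, \emph{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. 27 (1990).

\bibitem[Hir10]{Hir10} E.~Hironaka, \emph{Small dilatation mapping classes coming from the simplest hyperbolic braid}, Algebr. Geom. Topol. 10 (2010).

\bibitem[HL06]{HL06} P.~Hubert and E.~Lanneau, \emph{Veech groups without parabolic elements}, Duke Math. J. 133 (2006).

\bibitem[Lew89]{Lew89} J.~Lewowicz, \emph{Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. 20 (1989).

\bibitem[LP22]{LP22} L.~Liechti and J.~Pankau, \emph{The geometry of bi-Perron numbers with real or unimodular Galois conjugates}, Int. Math. Res. Not. (2022).

\bibitem[Lin84]{Lin84} D.~Lind, \emph{The entropies of topological Markov shifts and a related class of algebraic integers}, Ergodic Theory Dynam. Systems 4 (1984).

\bibitem[Mas86]{Mas86} H.~Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. 53 (1986).

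\bibitem[McM00]{McM00} C.~T.~McMullen, \emph{Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem[McM03]{McM03} C.~T.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Pan20]{Pan20} J.~Pankau, \emph{Salem number stretch factors and totally real fields arising from Thurston's construction}, Geom. Topol. 24 (2020).

\bibitem[SS15]{SS15} H.~Shin and B.~Strenner, \emph{Pseudo-Anosov mapping classes not arising from Penner's construction}, Geom. Topol. 19 (2015).

\bibitem[Str17]{Str17} B.~Strenner, \emph{Algebraic degrees of pseudo-Anosov stretch factors}, Geom. Funct. Anal. 27 (2017).

\bibitem[Thu86]{Thu86} W.~P.~Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986).

\bibitem[Thu14]{Thu14} W.~P.~Thurston, \emph{Entropy in dimension one}, Frontiers in complex dynamics, Princeton Univ. Press (2014).

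\bibitem[Tsa24]{Tsa24} C.~C.~Tsang, \emph{Horizontal Goodman surgery and almost equivalence of pseudo-Anosov flows}, arXiv:2401.01847.

\bibitem[Tsa26]{Tsa26} C.~C.~Tsang, \emph{From pseudo-Anosov flows on graph manifolds to totally periodic flows}, arXiv:2603.27362.

\end{thebibliography}

\end{document}
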